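# Wild implies undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over an infinite field, every wild algebra has an undecidable theory of modules, as conjectured by Prest. The same holds for the maximal Cohen–Macaulay modules over a local algebra of wild Cohen–Macaulay type.

## Introduction

Let $k$ be an infinite field and $\Lambda$ a $k$-algebra. A category of $\Lambda$-modules is *wild* if the modules over every finite-dimensional algebra can be embedded in it by an exact functor preserving indecomposability and non-isomorphism. (Precise definitions are in §1.) For instance, Crabbe and Leuschke [CL] proved that the maximal Cohen–Macaulay (MCM) modules over $k[\![x_0,\dots,x_d]\!]/(f)$ form a wild category when $d\ge 2$ and $f\neq0$ has order at least $4$.

Wildness is usually taken to mean that classification is impossible. The definition does not say this. It sends a hard problem into the category, but gives no way of reading the problem back out. Prest conjectured a precise form of the expected statement: *the first-order theory of modules over a wild finite-dimensional algebra is undecidable* (see [P1, Ch. 17] and [GP]).

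The theory of modules over the free algebra $k\langle x,y\rangle$ is undecidable by work of Baur [B] and Kokorin–Mart'yanov [KM]. Toffalori [T] treated lattices over certain group rings. To our knowledge, the strongest general result on the conjecture is the following.

**Theorem** ([P2], [GP]). *A finite-dimensional algebra over an algebraically closed field has an undecidable theory of modules if it is strictly wild or, more generally, finitely controlled wild.*

Both hypotheses restrict the homomorphisms between the embedded modules. In the first case the embedding is full. In the second, the extra homomorphisms are those factoring through sums of copies of one fixed module. We remove these hypotheses, and treat MCM modules at the same time (Theorem 13).

**Main Theorem.** *Let $\mathcal C$ be either*

*(a) the category of finite-dimensional modules over a $k$-algebra $\Lambda$, or*

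*(b) the category of MCM modules over a Cohen–Macaulay local $k$-algebra $\Lambda$ with residue field $k$.*

*If $\mathcal C$ is wild, then there are an exact functor $E$ from finite-dimensional $k\langle x,y\rangle$-modules to $\mathcal C$, an interpretation $G$, and an integer $g\geq1$ such that*
$$G(E(X))\cong X^{(g)}$$
*naturally in $X$. Every class of $\Lambda$-modules containing $\mathcal C$ has an undecidable theory.*

An interpretation is a fixed construction by systems of linear equations over $\Lambda$. The theorem proves the conjecture above, both for all modules and for finite-dimensional ones. It applies to the hypersurfaces of [CL] and to the wild curve singularities of [DG]. Corollary 14 restates the conclusion as an unsolvable problem about extending homomorphisms. The other half of Prest's conjecture, that tame algebras have decidable theories, is not addressed here.

The argument in [CL] takes a family of modules with parameters, replaces the parameters by commuting matrices, and recovers the matrices by a calculation special to that family. We show that in any wild category enough of this recovery is automatic. At the generic point of a two-parameter family, the parameters occur as eigenvalues of definable operators. These operators may have nilpotent parts, which we get around by choosing the commuting matrices suitably.

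In §1 we give the definitions and a criterion for undecidability. In §2 we prove the Main Theorem.

## 1. Wildness and Undecidability

We use the definition of wildness in [CL], which goes back to Drozd [D2]. Functors are $k$-linear throughout.

**Definition 1.** A full subcategory $\mathcal C$ of the $\Lambda$-modules is *wild* if, for every finite-dimensional $k$-algebra $K$, there is a *representation embedding* $\mathcal E\colon\operatorname{mod}K\to\mathcal C$. This means an exact functor preserving indecomposability and non-isomorphism.

Such a functor takes non-split exact sequences to non-split ones. Indeed, if it splits $0\to Z\to L\to Y\to0$, then $L\cong Z\oplus Y$. Counting dimensions then shows that $\operatorname{Hom}(Y,L)\to\operatorname{Hom}(Y,Y)$ is onto. This is the only consequence of wildness that we use.

**Definition 2.** A *pp formula* $\phi$ is given by a pair of matrices $A,B$ over $\Lambda$. In a module $M$ it defines the subspace
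$$\phi(M)=\{u\in M^n : Au+Bw=0\text{ for some tuple }w\text{ from }M\}.$$
Subspaces of this form are called *definable*, and so are quotients $\phi(M)/\psi(M)$ with $\psi(M)\subseteq\phi(M)$. An endomorphism of such a quotient is *definable* if the preimage of its graph in $\phi(M)\times\phi(M)$ is definable.

An *interpretation* $G$ consists of pp formulas $\phi,\psi,\rho_x,\rho_y$. A module $M$ is *admissible* if $\psi(M)\subseteq\phi(M)$ and each of $\rho_x,\rho_y$ defines an endomorphism of $\phi(M)/\psi(M)$. In that case $G(M)$ denotes this quotient, regarded as a $k\langle x,y\rangle$-module.

Admissibility is a finite list of inclusions between definable subspaces. For $\rho=\rho_x,\rho_y$, they say that $\psi\times\psi\subseteq\rho\subseteq\phi\times\phi$, that $\phi$ lies in the first projection of $\rho$, and that $(0,u)\in\rho$ implies $u\in\psi$.

**Remark 3.** Definable subspaces are closed under finite sums, intersections, products and projections. It follows that linear combinations and composites of definable endomorphisms are definable, as are their kernels and images.

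If $w,w'$ are definable endomorphisms with $\ker w\subseteq\ker w'$ and $\operatorname{im}w'\subseteq\operatorname{im}w$, then $wz\mapsto w'z$ is a definable endomorphism of $\operatorname{im}w$. In each of these constructions, the new formulas are built from the old ones without reference to $M$.

One might hope simply to invert a given representation embedding. This cannot be done in general.

**Example 4.** Let $K=k[t]/(t^4)$ and $\Lambda=k\langle p,q\rangle/(p^2,q^2,(p+q)^4)$, with $t=p+q$. Then $\Lambda$ is local, and it is free over $K$ with basis $1,p$. The exact functor $\mathcal E=\Lambda\otimes_K-$ takes $k[t]/(t^i)$ to a cyclic module of dimension $2i$. It is therefore a representation embedding.

An additive left inverse on the full subcategory of modules $\mathcal E(X)$ would give a ring homomorphism $\Lambda^{\mathrm{op}}\to K$ fixing $t$. But $p$ and $q$ have square zero, so both would map into $(t^2)$, and so would $t$.

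Our source of undecidability is the word problem for semigroups. A *quasi-identity* is an assertion that finitely many equations between words in letters $t_1,\dots,t_m$ imply one further equation.

**Theorem 5** (Gurevich [G]; see also [GL]). *No algorithm, terminating on all inputs, accepts every quasi-identity that holds in all semigroups and rejects every quasi-identity that fails in some finite semigroup.*

We say that a class of $\Lambda$-modules has an *undecidable theory* if there is a finite set $\Lambda_0\subseteq\Lambda$ with the following property: no algorithm decides which first-order sentences with coefficients in $\Lambda_0$ hold throughout the class. This makes sense even for uncountable $\Lambda$. For a recursively presented $\Lambda$ it implies undecidability in the usual sense.

**Proposition 6.** *Let $\mathcal K$ be a class of $\Lambda$-modules and $G$ an interpretation. Suppose that for every finite-dimensional $k\langle x,y\rangle$-module $X$ there is an admissible $M\in\mathcal K$ with $G(M)\cong X^{(g)}$ for some $g\ge1$. Then $\mathcal K$ has an undecidable theory.*

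*Proof.* Let $\Lambda_0$ be the set of coefficients occurring in $G$. For any $k\langle x,y\rangle$-module $X$, let the letter $t_i$ act on the subspace $yX$ as $yx^i$. From a quasi-identity $q$ we can compute the following sentence $\sigma_q$:

> If $M$ is admissible and the premises of $q$ hold as equations of operators on $yG(M)$, then so does the conclusion of $q$.

If $q$ holds in all semigroups, then $\sigma_q$ holds in every module.

Suppose instead that $q$ fails at elements $s_1,\dots,s_m$ of a finite semigroup. Adjoin an identity and let $V$ be the resulting monoid algebra. On $X=V^{(m+1)}$ set
$$x(v_0,\dots,v_m)=(0,v_0,\dots,v_{m-1}),\qquad y(v_0,\dots,v_m)=\Big(v_0+\sum_{i=1}^m s_iv_i,\,0,\dots,0\Big).$$
Then $yX\cong V$, and $t_i$ acts on it as multiplication by $s_i$. So $q$ fails on $yX^{(g)}$, and $\sigma_q$ fails in some $M\in\mathcal K$. A decision procedure for $\mathcal K$ would therefore contradict Theorem 5. ∎

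## 2. Proof of the Main Theorem

We use Grothendieck's generic freeness lemma [E, Theorem 14.4]. It says that a finitely generated module over a finitely generated algebra over a Noetherian domain $O$ becomes $O$-free after inverting one non-zero element of $O$.

**Notation 7.** Set $O=k[a,b]$ and $\mathbb F=k(a,b)$. For $t=(t_1,t_2)\in k^2$, let $\mathfrak m_t$ be the corresponding maximal ideal and $k_t=O/\mathfrak m_t$.

A *family* is a $\Lambda\otimes_kO$-module $\mathcal M$ that is free of finite rank over $O$. It gives an exact functor $F(L)=\mathcal M\otimes_OL$. We say that $\mathcal M$ *detects splitting at $t$* if, for every surjection $\pi\colon L\to k_t$ of finite-length $O$-modules, $F(\pi)$ splits only when $\pi$ does. This forces $\mathcal M\ne0$.

Let $\mathcal M^*=\operatorname{Hom}_O(\mathcal M,O)$, a right $\Lambda$-module, and put
$$\mathcal N=\mathcal M^*\otimes_\Lambda\mathcal M .$$
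The ring $O$ acts on $\mathcal N$ through $\mathcal M^*$, which we write on the left, and through $\mathcal M$, which we write on the right. As a module over $O\otimes_kO$, it is finitely generated. Evaluation gives a surjection $\operatorname{ev}\colon\mathcal N\to O$, linear for both actions.

The first lemma produces a central element of the kind used in the theory of separable functors [NVV].

**Lemma 8.** *Suppose $\mathcal M$ detects splitting at a Zariski-dense set of points of $k^2$. Then there is $\sigma\in\mathcal N$ with $a\sigma=\sigma a$, $b\sigma=\sigma b$ and $\operatorname{ev}(\sigma)\neq0$.*

*Proof.* Define $\partial\colon\mathcal N\to\mathcal N^2$ by $\partial(n)=(an-na,\ bn-nb)$. By generic freeness, $\operatorname{coker}\partial$ becomes free for the right $O$-action after inverting some $h\ne0$. Choose a point $t$ with $h(t)\neq0$ at which $\mathcal M$ detects splitting.

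Write $\mathcal N_t=\mathcal N\otimes_Ok_t$, a finitely generated left $O$-module, with induced maps $\partial_t$ and $\operatorname{ev}_t\colon\mathcal N_t\to k_t$. Since $\operatorname{Tor}_1^O(\operatorname{coker}\partial,k_t)=0$, the map $\ker\partial\to\ker\partial_t$ is onto. So it suffices to find an element of $\ker\partial_t$ on which $\operatorname{ev}_t$ is non-zero.

For every $O$-module $L$ we have $F(L)=\operatorname{Hom}_O(\mathcal M^*,L)$. Adjunction gives an isomorphism
$$\operatorname{Hom}_\Lambda(F(k_t),F(L))\cong\operatorname{Hom}_O(\mathcal N_t,L),$$
natural in $L$. Under it, the identity of $F(k_t)$ corresponds to $\operatorname{ev}_t$.

Let $Z=\ker\operatorname{ev}_t$. For $i\geq1$, let $L_i=\mathcal N_t/\mathfrak m_t^iZ$, a module of finite length, and let $\pi_i\colon L_i\to k_t$ be induced by $\operatorname{ev}_t$. The quotient map $\mathcal N_t\to L_i$ corresponds to a section of $F(\pi_i)$. Hence every $\pi_i$ splits.

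Fix $n\in\mathcal N_t$ with $\operatorname{ev}_t(n)=1$, and let $c$ be the class of $\partial_t(n)$ in $D=(Z\oplus Z)/\partial_t(Z)$. The splitting of $\pi_i$ says that $c\in\mathfrak m_t^iD$. Also $\mathfrak m_tc=0$, because $\mathfrak m_tn\subseteq Z$. Krull's intersection theorem now gives $c=0$. Thus $\partial_t(n)=\partial_t(z)$ for some $z\in Z$, and $n-z$ is the element required. ∎

Next we turn $\sigma$ into a pair of definable operators. The first step of the proof is Herzog's criterion for the vanishing of a tensor [H]. The second is modelled on the minimization of linear automata [S].

**Lemma 9.** *Keep the hypothesis of Lemma 8, and let $U=\mathcal M\otimes_O\mathbb F$. There are a definable space $V=\phi(U)/\psi(U)$, commuting definable endomorphisms $\alpha,\beta$ of $V$, and a non-zero $\bar v\in V$ such that $\alpha\bar v=a\bar v$ and $\beta\bar v=b\bar v$.*

*Proof.* The formulas have coefficients in $\Lambda$, which commutes with $\mathbb F$. So all definable subspaces of powers of $U$ are finite-dimensional $\mathbb F$-spaces, and definable endomorphisms are $\mathbb F$-linear. Let $U^*=\operatorname{Hom}_{\mathbb F}(U,\mathbb F)$.

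We first claim that if $\sum_{i=1}^r\xi_i\otimes u_i=0$ in $U^*\otimes_\Lambda U$, then $(u_1,\dots,u_r)$ lies in a definable subspace on which the functional $(\xi_1,\dots,\xi_r)$ vanishes.

To see this, extend $u_1,\dots,u_r$ to a generating family $(u_i)$ of $U$ over $\Lambda$, with defining relations $\sum_i\lambda_{li}u_i=0$. Set $\xi_i=0$ for the new indices. By right exactness of the tensor product, there are $\eta_l\in U^*$, almost all zero, with $\xi_i=\sum_l\eta_l\lambda_{li}$ for every $i$. Consider the finitely many equations $\sum_i\lambda_{li}y_i=0$ for which $\eta_l\ne0$. Every solution satisfies $\sum_{i\leq r}\xi_i(y_i)=0$. Projecting the solution space to the first $r$ coordinates proves the claim.

Now write $\sigma=\sum_{i=1}^n\xi_i\otimes v_i$. This gives $v\in U^n$ and a functional $\xi$ on $U^n$ with $\xi(v)=\operatorname{ev}(\sigma)\ne0$. Let $C$ be the smallest definable subspace of $U^n$ containing $v$. Let $C_0$ be the largest definable subspace of $C$ on which $\xi$ vanishes. Both exist, by Remark 3 and finite-dimensionality. Set $V=C/C_0$; the class $\bar v$ of $v$ is non-zero.

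Let $s\in\{a,b\}$ and apply the claim to the relation $s\sigma-\sigma s=0$. We obtain a definable subspace $\Gamma_s\subseteq U^n\times U^n$ containing $(v,sv)$ such that
$$\xi(y')=s\,\xi(y)\qquad\text{for all }(y,y')\in\Gamma_s .$$
After intersecting, we may assume $\Gamma_s\subseteq C\times C$. The first projection of $\Gamma_s$ is definable and contains $v$, so it equals $C$. The subspace
$$\{y' : (y,y')\in\Gamma_s\text{ for some }y\in C_0\}$$
is definable and killed by $\xi$, so it lies in $C_0$. Therefore $\Gamma_s+(C_0\times C_0)$ is the preimage of the graph of an endomorphism of $V$, and this endomorphism takes $\bar v$ to $s\bar v$.

Call the two endomorphisms $\alpha$ and $\beta$. The preimage in $C$ of $\ker(\alpha\beta-\beta\alpha)$ is definable and contains $v$, so it is all of $C$. Hence $\alpha$ and $\beta$ commute. ∎

The operators $\alpha$ and $\beta$ need not equal $a$ and $b$. To get around this, we use a variant of Drozd's encoding [D1] of two arbitrary matrices by two commuting ones, in which the information is stored in widely separated monomials.

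**Definition 10.** Let $e\geq1$, let $X$ be a $k\langle x,y\rangle$-module, and give $O$ its standard grading. Define a linear map $X\otimes_kO_{2e}\to X$ by
$$z\otimes a^{2e}\mapsto z,\qquad z\otimes a^eb^e\mapsto xz,\qquad z\otimes b^{2e}\mapsto yz,$$
and by zero on all other monomials. Let $J_e(X)$ be the quotient of $X\otimes_kO$ by the kernel of this map and by all elements of degree greater than $2e$.

Thus $J_e(X)$ is a graded $O$-module, with components $X\otimes_k O_i$ for $i<2e$ and $X$ in degree $2e$. The functor $J_e$ is exact.

**Proposition 11.** *Suppose $\mathcal M$ detects splitting at a Zariski-dense set of points. After a translation of the coordinates $a,b$, there are integers $e,g\geq1$ and an interpretation $G$ such that $F(J_e(X))$ is admissible and*
$$G(F(J_e(X)))\cong X^{(g)},$$
*naturally in the $k\langle x,y\rangle$-module $X$.*

*Proof.* Take $V,\alpha,\beta$ from Lemma 9, and set $\mu=\alpha-a$ and $\nu=\beta-b$. These commuting operators have a common null vector. Decompose $V=V'\oplus V''$ as a module over the Artinian ring $\mathbb F[\mu,\nu]$, so that:

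- $V'\ne0$, and $\mu,\nu$ are nilpotent on $V'$;
- $c_1\mu+c_2\nu=1$ on $V''$, for some $c_1,c_2\in\mathbb F[\mu,\nu]$.

Choose $p,q\geq0$ with $\mu^p\nu^q\ne0$ on $V'$ and with $j=p+q$ as large as possible.

We now spread these data out over an open subset of the plane. A matrix over $\Lambda$ acts on tuples from $\mathcal M$ as a matrix over $O$. After inverting an element of $O$, that matrix has free kernel, image and cokernel. So there is $h\neq0$ with the following property. For each of the four formulas $\chi$ defining $V,\alpha,\beta$, the module $\chi(\mathcal M_h)$ is a direct summand of a power of $\mathcal M_h$, and
$$\chi(F(L))=\chi(\mathcal M_h)\otimes L\qquad\text{for every $O[h^{-1}]$-module }L .$$
Invert more elements, so that $V'$ and $V''$ come from free $O[h^{-1}]$-modules $P'$ and $P''$ on which $\alpha,\beta,c_1,c_2$ are defined. The same four formulas then define, in $F(L)$, the space
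$$(P'\otimes L)\oplus(P''\otimes L)$$
together with the operators $\alpha=a+\mu$ and $\beta=b+\nu$.

Choose $t\in k^2$ with $h(t)\ne0$ at which the matrix of $\mu^p\nu^q$ on $P'$ does not vanish. Translate $a,b$, and with them $\alpha,\beta$, so that $t=0$. This changes neither $\mu,\nu$ nor the definability of $\alpha,\beta$. Put $\mathfrak m=(a,b)$, and let $\theta\ne0$ be the endomorphism of $P'/\mathfrak mP'$ induced by $\mu^p\nu^q$.

Choose $e>j$. If $k$ has characteristic $\ell>0$, take $e$ to be a power of $\ell$. Set $L=J_e(X)$, so that $\mathfrak m^{2e+1}L=0$.

We first isolate $P'\otimes L$. Every monomial of degree $2e+j+1$ in $\alpha,\beta$ kills it. On the other hand, if $z\in P''\otimes L$ satisfies $\alpha z=\beta z=0$, then
$$z=(c_1\mu+c_2\nu)z=-(ac_1+bc_2)z .$$
The last operator is nilpotent, so $z=0$. It follows that $P'\otimes L$ is exactly the common kernel of the monomials of degree $2e+j+1$ in $\alpha,\beta$. It is therefore definable, by formulas independent of $X$.

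Now let $(r,s)$ be one of $(2e,0)$, $(e,e)$, $(0,2e)$. On $P'\otimes L$ we have
$$\alpha^{r+p}\beta^{s+q}=\sum_{i,l}\binom{r+p}{i}\binom{s+q}{l}\,\mu^i\nu^l\,a^{r+p-i}b^{s+q-l}.$$
The terms with $i+l>j$ vanish by the choice of $j$. Those with $i+l<j$ vanish because $\mathfrak m^{2e+1}L=0$. When $i+l=j$, the monomial in $a,b$ has degree $2e$, and its exponent of $a$ differs from $r$ by at most $j<e$. By Definition 10, it kills $L$ unless $i=p$. Hence
$$\alpha^{r+p}\beta^{s+q}=\binom{r+p}{p}\binom{s+q}{q}\,\mu^p\nu^q\,a^rb^s .$$
The binomial coefficients are non-zero in $k$. In characteristic $\ell$ they equal $1$ by Lucas's theorem, since $e$ divides $r$ and $s$, and $p,q<e$.

Dividing by these constants gives three definable endomorphisms $w_0,w_1,w_2$ of $P'\otimes L$. Each factors as
$$P'\otimes L\twoheadrightarrow(P'/\mathfrak mP')\otimes_kL_0\longrightarrow(P'/\mathfrak mP')\otimes_kL_{2e}\hookrightarrow P'\otimes L .$$
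With $L_0=L_{2e}=X$, the middle maps are $\theta\otimes1$, $\theta\otimes x$ and $\theta\otimes y$, respectively. So
$$\operatorname{im}w_0=(\operatorname{im}\theta)\otimes_kX,$$
and the rules $w_0z\mapsto w_1z$ and $w_0z\mapsto w_2z$ are the operators $1\otimes x$ and $1\otimes y$ on this space. By Remark 3, the space and the two operators are given by an interpretation $G$ independent of $X$. Take $g=\operatorname{rank}\theta$. ∎

It remains to find a suitable family in a wild category.

**Lemma 12.** *Let $\mathcal C$ be a wild category as in the Main Theorem. There are a finitely generated ideal $\mathfrak a$ of $\Lambda$, an exact functor $H$ from finite-length $O$-modules to $\mathcal C$, and a family $\mathcal M$ such that*
$$H(L)/\mathfrak aH(L)\cong\mathcal M\otimes_OL$$
*naturally in $L$, and $\mathcal M$ detects splitting at a Zariski-dense set of points. In case (a) one can take $\mathfrak a=0$.*

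*Proof.* Let $K$ be the Kronecker algebra with three arrows, so that a $K$-module $Z$ consists of three linear maps $\gamma_0,\gamma_1,\gamma_2\colon Z_0\to Z_1$. Let $Y$ be the $K\otimes_kO$-module given by the maps $1,a,b\colon O\to O$. The functor $Y\otimes_O-$ is exact and fully faithful. Choose a representation embedding $\mathcal E\colon\operatorname{mod}K\to\mathcal C$, and set $H(L)=\mathcal E(Y\otimes_OL)$.

In case (a), let $\mathfrak a=0$. In case (b), let $\mathfrak a$ be generated by a system of parameters, to be chosen below. In both cases $\bar{\mathcal E}=\mathcal E/\mathfrak a\mathcal E$ is exact and has finite-dimensional values. Therefore $\bar{\mathcal E}\cong B\otimes_K-$, where $B=\bar{\mathcal E}(K)$ is projective as a right $K$-module. It follows that $\mathcal M=B\otimes_KY$ is free of finite rank over $O$, and we have the stated isomorphism.

In case (a), $\mathcal M$ detects splitting at every point, by the observation after Definition 1.

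For case (b), we first reduce the question at $t$ to a single exact sequence, the almost split sequence ending in $Y_t=Y\otimes_Ok_t$. Explicitly, $\operatorname{Ext}^1_K(Y_t,Z)$ is the cokernel of
$$\delta_t\colon Z_0\to Z_1\oplus Z_1,\qquad z\mapsto(\gamma_1z-t_1\gamma_0z,\ \gamma_2z-t_2\gamma_0z).$$
Let $\operatorname{pr}_1,\operatorname{pr}_2$ be the coordinates on $k^2$. Define a $K$-module $W_t$ by $(W_t)_1=k^2$ and
$$(W_t)_0=\{(u_0,u_1,u_2)\in(k^2)^3 : \operatorname{pr}_1(u_1-t_1u_0)+\operatorname{pr}_2(u_2-t_2u_0)=0\},$$
with $\gamma_i(u_0,u_1,u_2)=u_i$. The functional $(\operatorname{pr}_1,\operatorname{pr}_2)$ identifies $\operatorname{Ext}^1_K(Y_t,W_t)$ with $k$. Let $\varepsilon_t$ be the class of $((1,0),(0,0))$, which has value $1$.

Every non-zero class $(z_1,z_2)\in\operatorname{Ext}^1_K(Y_t,Z)$ has $\varepsilon_t$ as a pushout. Indeed, choose a functional $(\lambda_1,\lambda_2)$ on $Z_1\oplus Z_1$ that kills $\operatorname{im}\delta_t$ and takes the value $1$ on $(z_1,z_2)$. The map $(\lambda_1,\lambda_2)\colon Z_1\to k^2$ extends to a homomorphism $Z\to W_t$ carrying the class to $\varepsilon_t$. So $\mathcal M$ detects splitting at $t$ whenever $\bar{\mathcal E}(\varepsilon_t)$ is non-split.

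Replacing $t_1,t_2$ by $a,b$ in these formulas exhibits the $\varepsilon_t$ as the fibers of one exact sequence of $O$-free $K\otimes_kO$-modules. Apply $\mathcal E(K)\otimes_K-$ to it. We obtain an exact sequence
$$0\to\mathcal W\to\mathcal X\to\mathcal Y\to0$$
of finitely generated $\Lambda[a,b]$-modules, with fibers $\mathcal E(\varepsilon_t)$.

Choose a finite free presentation $Q_1\to Q_0\to\mathcal Y\to0$ and a lift $Q_0\to\mathcal X$. The induced map $Q_1\to\mathcal W$ defines an element
$$c\in D=\operatorname{coker}\big(\operatorname{Hom}(Q_0,\mathcal W)\to\operatorname{Hom}(Q_1,\mathcal W)\big).$$
Cokernels commute with base change. So $\mathcal E(\varepsilon_t)$ splits if and only if $c$ vanishes in $D_t=D\otimes_Ok_t$. Likewise, $\bar{\mathcal E}(\varepsilon_t)$ splits if and only if $c$ vanishes in $D_t/\mathfrak aD_t$. In particular, $c$ is non-zero in every $D_t$.

Let $\mathfrak n$ be the maximal ideal of $\Lambda$. The module $\operatorname{gr}_{\mathfrak n}D$ is finitely generated over the finitely generated $O$-algebra $(\operatorname{gr}_{\mathfrak n}\Lambda)[a,b]$. By generic freeness, there is a single $h\ne0$ such that $(D/\mathfrak n^ND)_h$ is a finitely generated projective $O[h^{-1}]$-module for all $N$.

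Pick a point $t$ with $h(t)\neq0$. By Krull's intersection theorem, $c$ is non-zero in $D_t/\mathfrak n^ND_t$ for some $N$. Projectivity implies the same, with this $N$, at all points of a non-empty open set. Any system of parameters inside $\mathfrak n^N$ now generates a suitable ideal $\mathfrak a$. ∎

**Theorem 13.** *Let $\mathcal C$ be a wild category as in (a) or (b) of the Main Theorem. There are an exact functor $E$ from finite-dimensional $k\langle x,y\rangle$-modules to $\mathcal C$, an interpretation $G$, and $g\ge1$ such that each $E(X)$ is admissible and $G(E(X))\cong X^{(g)}$ naturally in $X$. Every class of $\Lambda$-modules containing $\mathcal C$ has an undecidable theory.*

*Proof.* Take $\mathfrak a,H,\mathcal M$ from Lemma 12, and apply Proposition 11 to $\mathcal M$. Set $E=H\circ J_e$. The interpretation from Proposition 11 takes $E(X)/\mathfrak aE(X)$ to $X^{(g)}$.

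If $\mathfrak a\neq0$, then $\Lambda$ is commutative and $\mathfrak a=(x_1,\dots,x_d)$. In each formula, replace every equation $u=0$ by $\exists z_1\cdots\exists z_d\,(u=\sum x_iz_i)$. The resulting interpretation $G$ has the same value on $M$ as the original one has on $M/\mathfrak aM$. This proves the first assertion, and the second follows from Proposition 6. ∎

The multiplicity $g$ is invisible to first-order logic. Since $k$ is infinite, each quotient $\phi(X)/\psi(X)$ is zero or infinite. The Baur–Monk theorem (see [P1, Ch. 2]) says that the sizes of these quotients, counted as finite numbers or $\infty$, determine the theory of a module. So $X$ and $X^{(g)}$ are elementarily equivalent. In case (a), Proposition 11 applies to all $X$, so the full theory of $k\langle x,y\rangle$-modules is interpreted in the theory of $\Lambda$-modules.

We close with a form of the result that does not mention logic.

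**Corollary 14.** *Let $\mathcal C$ be the category of finite-dimensional modules over a wild algebra, or of MCM modules over a Cohen–Macaulay local $k$-algebra of wild type with residue field $k$. For example, $\mathcal C$ may consist of the MCM modules over $k[\![x_0,\dots,x_d]\!]/(f)$, where $d\ge2$ and $f\ne0$ has order at least $4$.*

*There is a finite set $\Lambda_0$ of ring elements for which the following problem is algorithmically unsolvable. Given homomorphisms $u\colon A\to B$ and $u'\colon A'\to B'$ of finitely presented modules, described by matrices with entries in $\Lambda_0$, decide whether*
$$\operatorname{Hom}(u,M)\text{ surjective}\quad\Longrightarrow\quad\operatorname{Hom}(u',M)\text{ surjective}$$
*holds for every $M\in\mathcal C$.*

*Proof.* The hypersurfaces are wild by the Main Theorem of [CL]. Enlarge the set $\Lambda_0$ of Proposition 6 to contain $0$ and $\pm1$. Each sentence $\sigma_q$ used there says that finitely many inclusions of the form $\chi(M)\subseteq\chi'(M)$, with $\chi,\chi'$ pp formulas, imply one more.

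For such an inclusion, let $A$ be the module whose generators are all the variables of $\chi$ and whose relations are its equations. Form $B$ by adjoining the bound variables and the equations of $\chi'$. The inclusion holds in $M$ exactly when $\operatorname{Hom}(B,M)\to\operatorname{Hom}(A,M)$ is surjective. Finitely many inclusions correspond to a direct sum of such maps. An algorithm for the stated problem would therefore decide whether $\sigma_q$ holds throughout $\mathcal C$, contradicting Theorem 5 as before. ∎
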